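# Relaxation Time of Local Shuffles

Claude

*Autonomous unpublished manuscript*

**Abstract.** A shuffle of $n$ cards is *$s$-local* if any two of its moves disagree on at most $s$ cards. Caputo, Liggett and Richthammer proved that a deck shuffled by transpositions has the same relaxation time as one of its cards. We prove an approximate version, with two cards in place of one, for every $s$-local shuffle with $s\le(\frac13-\epsilon)n$. Apart from parity, the relaxation time of the entire deck is within a factor $O(\log^7 n)$ of that of a pair of cards, and within a factor $O(\log n)$ if $s\le n^{1-\epsilon}$. No symmetry, reversibility or geometry is assumed. The same argument shows that random reversible circuits on $d$ bits have spectral gap of order $1/d$ on the whole alternating group, as conjectured by Hoory and Brodsky.

## 1 Introduction

The overlapping cycles shuffle of Jonasson [15] has two moves. One brings the $m$th card to the top, and the other brings the $n$th card to the top. Angel, Peres and Wilson [2] found the relaxation time of a single card and asked whether the whole deck mixes within a factor $\log n$ of it. Blumberg, Morris and Oberschelp [5] came within a factor $\log^3 n$ when $m/n$ is bounded away from $0$ and $1$, by following three cards until they meet in a 3-cycle.

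Behind this lies a question about all shuffles: when do a few cards determine how fast the deck converges? For mixing times there is a counting obstruction. A shuffle with boundedly many moves needs order $n\log n$ steps to reach most permutations, while a few cards may mix in $O(\log n)$ steps. The relaxation time has no such obstruction, so it is the natural quantity for a general law.

The model for such a law is Aldous's conjecture, proved by Caputo, Liggett and Richthammer [7]: for any weighted set of transpositions, the deck has the spectral gap of one card. There are versions for conjugacy classes [19] and for some shuffles that randomize subsets of the deck [1]. There is also a log-Sobolev version for the torus shuffle [20]. All of these use the special form of the moves.

For general moves, the main tool is due to Babai, Beals and Seress [3] (see also [4]). They use commutators to turn a permutation moving fewer than $(\frac13-\epsilon)n$ points into a 3-cycle. Helfgott, Seress and Zuk [13] then bound spectral gaps by comparison with the walk generated by all 3-cycles. That walk has gap $3/(n-1)$, so the comparison loses a factor of order $n$. Kassabov's expanders [16] avoid this loss through the algebraic structure of specially chosen generators.

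We remove the factor $n$, up to logarithms, for every local shuffle. We use the commutators of [3], but stop them at a size that depends on the representation under study. At the right size a permutation isolates one card, as in the isolation lemma of Valiant and Vazirani [21], and pairwise independence suffices to prove this.

Our results concern relaxation times, and we do not improve the mixing time bound of [5]. Nor do we treat shuffles such as two uniformly random permutations, whose moves disagree on nearly every card. See [8] for that problem.

## 2 Main Theorem

A *shuffle* is a probability distribution on $S_n$, and the elements of its support are its *moves*. Let $\pi_t$ be the product of $t$ independent moves, with later moves on the left. The shuffle is *$s$-local* if any two moves $g,h$ satisfy $g(i)\ne h(i)$ for at most $s$ values of $i$. We also allow continuous time, where each move is applied at its own rate. There, $s$-local means that each move displaces at most $s$ cards.

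For example, the overlapping cycles shuffle is $(n-m+1)$-local. In continuous time, the torus shuffle is $\sqrt n$-local, and reversing blocks of at most $L$ cards is $L$-local.

We compare three times.

- The *relaxation time* $t_{\rm rel}$ is the least $t$ at which the transition operator of the deck has $\ell^2$ norm at most $\frac12$ on functions orthogonal to the constants and to the sign. We remove the sign because parity may be conserved.
- The *two-card relaxation time* $t^{(2)}_{\rm rel}$ is defined in the same way for the positions of two cards, on functions of mean zero.
- The *two-card mixing time* $T$ is the least $t$ at which every transition probability of two cards is within a factor $1\pm\frac12$ of $\frac1{n(n-1)}$.

**Theorem 2.1.** *Fix $\epsilon\in(0,\frac13)$ and let $n$ be sufficiently large. Consider any $s$-local shuffle with $1\le s\le(\frac13-\epsilon)n$, and put*
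$$R=\frac{\log n}{\log (n/s)}.$$
*Then*
$$t^{(2)}_{\rm rel}\ \le\ t_{\rm rel}\ \le\ \mathcal A R^6\,T\ \le\ 3\mathcal A R^6\log_2(n)\; t^{(2)}_{\rm rel},$$
*where $\mathcal A$ depends only on $\epsilon$.*

We always have $R\le\log n$, and $R\le1/\epsilon$ if $s\le n^{1-\epsilon}$. It follows that any $k\le n-2$ cards mix in time $O(R^6Tk\log n)$. In continuous time with symmetric rates, the theorem compares the spectral gap $\gamma$ of the deck, apart from the sign, with the gap $\gamma_2$ of two cards:
$$\frac{c\,\gamma_2}{R^6\log n}\le\gamma\le\gamma_2 .$$

One card is not enough. The permutations preserving a partition of the deck into pairs are generated by moves of support at most $4$. They mix one card but never mix the deck.

The constant $\frac13$ cannot be raised above $\frac12$. Each affine transvection of $\mathbb F_2^d$ moves half of the points, and together they generate only the affine group, which is 2-transitive.

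The proof applies beyond local shuffles, and we give three examples.

**Corollary 2.2.** *For the overlapping cycles shuffle with $\epsilon<m/n<1-\epsilon$, we have $t_{\rm rel}\le\mathcal AT$, where $\mathcal A$ depends only on $\epsilon$.*

**Corollary 2.3.** *Let $\ell$ be a large prime and let the $n=\ell+1$ positions form the projective line over $\mathbb F_\ell$. Let $\tau$ be any permutation moving between $n/10$ and $n/4$ points. The simple random walk generated by $x\mapsto x+1$, $x\mapsto-1/x$, $\tau$ and their inverses has spectral gap at least $c/\log^6n$, apart from the sign.*

For the last example let the positions be the $n=2^d$ binary strings of length $d$. In each step, choose distinct wires $i,j,l$ and a Boolean function $h$ of two bits, all uniformly, and replace $x_i$ by $x_i+h(x_j,x_l)$. Such circuits go back to Gowers [12]. Hoory and Brodsky [14] conjectured that the gap on $k$-tuples is $\Omega(1/d)$ for all $k$. The best bound we know of for random reversible circuits that holds for all $k$ is $\Omega(d^{-3})$, due to Chen, Haah, Haferkamp, Liu, Metger and Tan [10].

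**Corollary 2.4.** *For large $d$, this walk on $A_n$ has spectral gap between $c/d$ and $1/d$, where $c>0$ is absolute. The same holds for its action on $k$-tuples, for every $1\le k\le n-2$.*

## 3 Movement of 2 Cards: Intuition and Notation

Throughout, $n$ is large and $c,C$ are positive constants depending only on $\epsilon$. For $g\in S_n$, let $|g|$ be the number of points that $g$ moves. We call $p(g)=|g|/n$ its *density*.

**Definition 3.1.** A random permutation $u$ is *$\eta$-uniform on pairs* if, for all $x\ne y$ and $x'\ne y'$,
$$\big|\,n(n-1)\,\mathbb P(ux=x',\,uy=y')-1\,\big|\le\eta .$$

If $B$ is a set of $qn$ points and $x\ne y$, such a permutation satisfies
$$(1-\eta)q\le\mathbb P(x\in uB)\le(1+\eta)q,\qquad \mathbb P(x,y\in uB)\le(1+\eta)q^2. \tag{1}$$

Fix a real orthogonal irreducible representation $V_\lambda$ of $S_n$ of dimension greater than $1$, and a unit vector $v\in V_\lambda$.

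**Definition 3.2.** The *cost* of a permutation $g$ is $\Delta(g)=\|gv-v\|$.

Cost behaves like a length:
$$\Delta(gh)\le\Delta(g)+\Delta(h),\qquad\Delta(g^{-1})=\Delta(g),\qquad\Delta(g)\le2. \tag{2}$$

A shuffle that barely contracts $v$ will supply many cheap permutations. The next theorem limits how cheap they can be. All our results follow from it.

**Theorem 3.3.** *For each $\epsilon\in(0,\frac13)$ there are $\eta\in(0,0.01]$ and $c>0$ such that the following holds for large $n$. Let $1\le s\le(\frac13-\epsilon)n$ and $\beta\ge0$. Suppose that*

**(A)** *some random permutation $u$ is $\eta$-uniform on pairs and has $\mathbb E\,\Delta(u)^2\le\beta^2$;*

**(B)** *for every real $x\in(0,\epsilon n]$ there is a permutation $g$ with $x\le|g|\le x+s$ and $\Delta(g)\le\beta$.*

*Then $\beta\ge cR^{-3}$.*

Here is the idea. We can view $v$ as a function of the positions of $k=n-\lambda_1$ cards. A random 3-cycle touches one of these cards with probability about $3k/n$, which explains the factor $n$ lost by comparison with 3-cycles. A permutation of large support touches many of the cards, and their effects on $v$ may cancel. A permutation moving a small multiple of $n/k$ points avoids both problems, because with probability bounded away from zero it moves exactly one of the $k$ cards.

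Section 4 derives (A) and (B) from the shuffle. Section 5 builds cheap permutations of every size. Section 6 shows that those of the right size cannot be cheap.

## 4 $s$-Monte Shuffles

The following class contains the Monte shuffles of Morris [18] and the 3-Monte shuffles used in [5].

**Definition 4.1.** A shuffle is *$s$-Monte* if a move can be generated as follows. First sample an *environment*. Given the environment, multiply finitely many independent random permutations, each having the property that any two of its possible values disagree on at most $s$ cards.

Two runs of the shuffle are *twins* if they use the same environments and are otherwise independent. The *separation time* $T'$ is the least $t$ at which twins disagree on at least $\epsilon n$ cards with probability at least $\frac12$.

An $s$-local shuffle is $s$-Monte with a trivial environment. We use the same terms in continuous time, where twins are simply independent runs. For an $s$-local shuffle, two independent runs at time $T$ agree on at most $\frac32$ cards in expectation. Markov's inequality then gives
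$$T'\le T. \tag{3}$$

**Lemma 4.2.** *Consider an $s$-Monte shuffle, or an $s$-local shuffle in continuous time. Let $j=\lceil\log_2(1/\eta)\rceil$ and $t=\max(jT,T')$. Put $\bar v=\mathbb E[\pi_tv]$ and $\delta=1-\|\bar v\|^2$. Then (A) and (B) hold with $\beta=4\sqrt\delta$.*

*Proof.* Let $N=n(n-1)$. Subtract the uniform kernel from the two-card kernel at time $T$. The entries of the difference are at most $1/(2N)$ in absolute value, so those of its $j$th power are at most $2^{-j}/N$. Hence $\pi_t$ is $\eta$-uniform on pairs.

If $\tilde\pi_t$ is an independent copy of $\pi_t$, then $u=\pi_t^{-1}\tilde\pi_t$ is also $\eta$-uniform on pairs. Moreover
$$\mathbb E\,\Delta(u)^2=\mathbb E\|\tilde\pi_tv-\pi_tv\|^2=2\delta .$$
This proves (A).

For (B), run twins up to time $t$. Let $W_r$ and $W'_r$ be their partial products, where $r$ counts the individual factors in Definition 4.1. In continuous time, $r$ is the time. The number $D_r=|W_r^{-1}W'_r|$ of disagreements starts at $0$ and never jumps by more than $s$.

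Let $J$ be the first $r$ with $D_r\ge x$, or the end of the run if there is none. Since $t\ge T'$, we have $x\le D_J\le x+s$ with probability at least $\frac12$.

Write $\pi_t=U_rW_r$, and let $z_r$ be the conditional expectation of $U_r^{-1}\bar v$ given the environments. Then $\|z_r\|\le1$. Also, $\langle W_rv,z_r\rangle$ is the conditional expectation of $\langle\pi_tv,\bar v\rangle$ given the environments and both runs up to $r$. It is therefore a bounded martingale with mean $1-\delta$. By optional stopping,
$$\mathbb E\|W_Jv-z_J\|^2\le2-2\,\mathbb E\langle W_Jv,z_J\rangle=2\delta .$$
The same holds for $W'$, with the same $z_J$. Thus $\mathbb E\,\Delta(W_J^{-1}W'_J)^2\le8\delta$. So some outcome has both $x\le D_J\le x+s$ and $\Delta(W_J^{-1}W_J')\le4\sqrt\delta$. ∎

## 5 Commutators of Every Size

In this section and the next we assume (A) and (B).

Let $g,h$ have supports $A,B$, and let $h'=uhu^{-1}$, which has support $uB$. The commutator $\kappa=g^{-1}h'^{-1}gh'$ moves exactly the points at which $gh'$ and $h'g$ differ. Define
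$$Z=|A\cap uB|,\qquad Q=|\{y\in A\cap uB:\ g^{-1}y\in uB\}| .$$
Then
$$Z-Q\le|\kappa|\le3Z. \tag{4}$$
For the upper bound, $gh'x=h'gx$ unless one of $x$, $gx$, $h'x$ lies in $A\cap uB$. For the lower bound, suppose $y\in A\cap uB$ and $x=g^{-1}y\notin uB$. Then $gh'x=y$, while $h'gx=h'y\ne y$.

Put $M=p(g)p(h)n$. By (1),
$$|\mathbb EZ-M|\le\eta M,\qquad\mathbb E[Z(Z-1)]\le(1+\eta)M^2,\qquad\mathbb EQ\le(1+\eta)p(h)M. \tag{5}$$

The first lemma is a two-sided form of the shrinking step in [3] and [13]. It fixes the value of $\eta$.

**Lemma 5.1.** *There are $\eta$ and $M_0$, depending only on $\epsilon$, with the following property. If $p(h)\le\frac13$ and $p(g)p(h)n\ge M_0$, then there is an even permutation $g*h$ with*
$$\tfrac15\,p(g)p(h)\le p(g*h)\le(3+\epsilon)\,p(g)p(h),\qquad\Delta(g*h)\le2\Delta(g)+2\Delta(h)+8\beta .$$

*Proof.* By (5), $\mathbb E(Z-M)^2\le2M+3\eta M^2$. Choose $\eta\le0.01$ and $M_0$ so that Chebyshev's inequality gives $|Z-M|\le\epsilon M/10$ with probability at least $0.9$.

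Since $\mathbb EQ\le0.35M$, we have $Q\le0.7M$ with probability at least $\frac12$. By (A), $\Delta(u)\le2\beta$ with probability at least $\frac34$. Some value of $u$ satisfies all three conditions. Let $g*h$ be the corresponding commutator $\kappa$, and apply (4) and (2). ∎

Repeating $g\mapsto g*g$ roughly squares the density each time, so it skips most sizes. We fill in the missing sizes by a binary expansion.

**Proposition 5.2.** *There are constants $c_1,c_2,M_1>0$ such that, for every $y\in[M_1/n,\,c_1]$, some even permutation $\tau$ has*
$$c_2y\le p(\tau)\le y,\qquad\Delta(\tau)\le CR^3\beta .$$

*Proof.* It suffices to get $cy\le p(\tau)\le Cy$, since we can then rescale $y$. We take $c_1$ small and $M_1$ large. Put $p_0=\min(2s/n,\,10^{-3})$.

**Step 1.** *For every $z\in[p_0,\frac13]$, some permutation has density in $[c_0z,z]$ and cost at most $C\beta$, where $c_0>0$ is a constant.*

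If $z\ge2s/n$, apply (B) with $x=\min(z/2,\epsilon)\,n$.

Otherwise $z\ge p_0=10^{-3}$. Apply (B) with $x=\epsilon n/2$ to get $g$ with $\frac\epsilon2\le p(g)\le\frac13-\frac\epsilon2$. Replacing $g$ by $g*g$ multiplies its density by at most
$$(3+\epsilon)\left(\tfrac13-\tfrac\epsilon2\right)\le1-\epsilon .$$
After a bounded number of replacements, the density lies in $[c,10^{-3}]$ and the cost is at most $C\beta$.

**Step 2.** Take $h_0$ from Step 1 with $z=p_0$. Write $q_i=p(h_i)$, and define $h_{i+1}=h_i*h_i$ as long as $q_i^2\ge y$. Then
$$q_i^2/5\le q_{i+1}\le4q_i^2,\qquad q_i\le10^{-3},\qquad\Delta(h_i)\le C4^i\beta .$$
Let $I$ be the last index, so that $q_I^2<y$. If $I\ge1$, then $1/n\le q_{I-1}^2\le(4p_0)^{2^I}$. Since $\log(1/(4p_0))\ge\frac12\log(n/s)$, this gives $2^I\le2R$. The same bound is trivial when $I=0$.

**Step 3.** Start with a permutation $g$ from Step 1 with $z=\frac13$. Since $c_1$ is small, $p(g)\ge y$. Now go through the stages $i=I,I-1,\dots,0$. In stage $i$, replace $g$ by $g*h_i$ as long as $p(g)q_i\ge5y$. Lemma 5.1 applies to each replacement and preserves $p(g)\ge y$.

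At the start of stage $i$ we have
$$p(g)\,q_i^2<25y .$$
For $i=I$ this follows from $q_I^2<y$. For $i<I$ it follows from $p(g)q_{i+1}<5y$.

If a stage makes two replacements, it therefore leaves $p(g)<400y$. No further replacement can then occur, because every $q_j\le10^{-3}$. So there are at most $I+2$ replacements in all. Each changes $\Delta(g)$ to at most $2\Delta(g)+C4^I\beta$. At the end,
$$\Delta(g)\le C8^I\beta\le CR^3\beta,\qquad y\le p(g)<\frac{5y}{c_0p_0}.$$

**Step 4.** Let $z$ be the point of $[p_0,\frac13]$ closest to $y/p(g)$. By the last display, these two numbers agree up to a constant factor. Take $h$ from Step 1 for this $z$, and let $\tau=g*h$. ∎

## 6 Movement of $k$ Cards

Let $\lambda'$ be the transpose of $\lambda$, and put $k=n-\max(\lambda_1,\lambda_1')$. Note that $k\ge1$. As in [16], we treat small and large $k$ separately.

The first lemma is the isolation step. It concerns $k$ cards, but uses only the law of $u$ on pairs.

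**Lemma 6.1.** *Suppose $k\le n/100$. Let $\tau$ be an even permutation of density $p\le\frac1{100k}$. Then*
$$\mathbb E\,\Delta(u\tau u^{-1})^2\ge kp .$$

*Proof.* Even permutations act in the same way on $V_\lambda$ and $V_{\lambda'}$, so we may assume $\lambda_1=n-k$. By Theorem A.1, we may regard $v$ as a function on the set $\Omega_k$ of $k$-tuples of distinct positions.

A *line in direction $i$* is a set of all $n-k+1$ tuples with given entries outside coordinate $i$. Summing over the lines in direction $i$ is an equivariant map to functions on $\Omega_{k-1}$. Since $V_\lambda$ does not occur there, $v$ sums to zero on every line.

Let $K(X,X')=\mathbb P(u\tau u^{-1}X=X')$. Then
$$\mathbb E\,\Delta(u\tau u^{-1})^2=\sum_{X,X'}K(X,X')\,\big(v(X)-v(X')\big)^2. \tag{6}$$

Fix a line $L$ in direction $i$, and let $Y$ be the support of $\tau$. For distinct $X,X'\in L$,
$$K(X,X')\le\sum_{y\in Y}\mathbb P(uy=X_i,\ u\tau y=X'_i)\le a,\qquad\text{where }a=\frac{(1+\eta)p}{n-1}.$$
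If $X_i$ is the only entry of $X$ in $uY$, then $u\tau u^{-1}X$ is another point of $L$. So (1) gives
$$\sum_{X'\in L\setminus\{X\}}K(X,X')\ge(1-\eta)p-(1+\eta)kp^2\ge0.97p .$$
Thus the nonnegative numbers $a-K(X,X')$, indexed by distinct $X,X'\in L$, have row sums at most $0.04p$. The same argument for $\tau^{-1}$ bounds their column sums.

Put $S=\sum_{X\in L}v(X)^2$. Since $v$ sums to zero on $L$,
$$\sum_{X,X'\in L}\big(v(X)-v(X')\big)^2=2(n-k+1)S .$$
Using $(v(X)-v(X'))^2\le2v(X)^2+2v(X')^2$ for the terms weighted by $a-K$, we get
$$\sum_{X,X'\in L}K(X,X')\big(v(X)-v(X')\big)^2\ge2a(n-k+1)S-0.16pS\ge pS .$$
Each tuple lies on $k$ lines, and two distinct tuples share at most one line. Summing over all lines and using (6) proves the lemma. ∎

When $k$ is proportional to $n$, 3-cycles have the right size. Here we need a little extra work, because $u$ need not be uniform on triples.

**Lemma 6.2.** *A uniformly random 3-cycle $\sigma$ satisfies*
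$$\mathbb E\,\Delta(\sigma)^2\le CR^6\beta^2+C/n .$$

*Proof.* We first find one cheap 3-cycle. Take $g=h$ from Proposition 5.2 with $y=1/(4\sqrt n)$. Then $c\le M\le\frac1{16}$, and (5) gives
$$\mathbb P(Z=1)\ge\mathbb EZ-\mathbb E[Z(Z-1)]\ge M/2 .$$
So some value of $u$ has $Z=1$ and $\Delta(u)\le C\beta$. For this value $Q=0$. By (4), the commutator is an even permutation moving between one and three points. It is therefore a 3-cycle $\sigma_0=(i_1\,i_2\,i_3)$, and $\Delta(\sigma_0)\le CR^3\beta$.

Now sample $u$ afresh and put $(x,y,z)=(ui_1,ui_2,ui_3)$. Given $u$, sample $u'$ from the law of $u$ conditioned on sending $i_1$ to $z$. Put $w=u'i_2$. By (1), the unconditional law of $u'$ is at most twice that of $u$. Define
$$\sigma_1=u\sigma_0u^{-1},\qquad\sigma_2=u'\sigma_0u'^{-1},\qquad\zeta=\sigma_2\sigma_1\sigma_2^{-1}.$$
By (2) and (A), $\mathbb E\,\Delta(\zeta)^2\le CR^6\beta^2$.

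Except with probability $O(1/n)$, neither $w$ nor $u'i_3$ belongs to $\{x,y\}$. In that case $\zeta=(x\,y\,w)$. Each pair $(x,y)$ of distinct points has probability at least $0.9/n^2$. Given $u$, each value $w\ne z$ has probability at least $0.9/n$. Since $\Delta\le2$, it follows that
$$\mathbb E\,\Delta(\zeta)^2\ge\tfrac12\,\mathbb E\,\Delta(\sigma)^2-O(1/n).\qquad∎$$

## 7 Spectral Gap

We now put the pieces together.

*Proof of Theorem 3.3.* Let $c_3=\min(c_1,\frac1{100})$ and $c_4=\min(c_3/M_1,\frac1{100})$.

Suppose $k\le c_4n$. Take $\tau$ from Proposition 5.2 with $y=c_3/k$. By Lemma 6.1 and (2),
$$c_2c_3\le\mathbb E\,\Delta(u\tau u^{-1})^2\le2\Delta(\tau)^2+8\beta^2\le CR^6\beta^2 .$$

Suppose instead that $k>c_4n$. For large $n$, Theorem A.2 gives $\mathbb E\,\Delta(\sigma)^2\ge2c_4$ for a uniform 3-cycle $\sigma$. Lemma 6.2 then gives $R^6\beta^2\ge c$. ∎

**Theorem 7.1.** *Let $1\le s\le(\frac13-\epsilon)n$. Every $s$-Monte shuffle, and every $s$-local shuffle in continuous time, satisfies*
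$$t_{\rm rel}\le CR^6\max(T,T').$$

*Proof.* Let $t$ be as in Lemma 4.2. That lemma and Theorem 3.3 give
$$\|\mathbb E[\pi_tv]\|^2\le1-cR^{-6}$$
for every unit vector $v$ in every irreducible representation other than the trivial and sign representations. Decomposing $\ell^2(S_n)$ into irreducibles gives the same bound for the squared norm of the transition operator at time $t$, on functions orthogonal to the constants and the sign. Now take a power of order $R^6$. ∎

*Proof of Theorem 2.1.* The middle inequality follows from Theorem 7.1 and (3). The first holds because mean-zero functions of two cards are orthogonal to the sign. For the last, at time $j\,t^{(2)}_{\rm rel}$ every two-card transition probability is within $2^{-j}$ of $\frac1{n(n-1)}$. Take $j=\lceil\log_2(2n^2)\rceil$. ∎

*Proof of Corollary 2.2.* As in [5], group the steps in pairs. Let the environment record how many times each move is used in a pair. The two orders of distinct moves disagree on three cards, so the two-step shuffle is 3-Monte.

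Let $t$ be the largest even integer less than $\min(m,n-m)$. At each even time $2j<t$, position $m$ holds card $m-2j$ in both twins. With probability $\frac14$, independently over $j$, the twins then use the two moves in opposite orders. This sends the card to position $2$ in one twin and to position $m+1$ in the other. At time $t$ it is still above position $m$ in the first twin and below it in the second.

So the number of disagreements dominates a Binomial$(t/2,\frac14)$ variable, and exceeds $\epsilon n/10$ with probability tending to $1$. Apply Theorem 7.1 with $\epsilon/10$ in place of $\epsilon$. It gives $t_{\rm rel}\le C\max(T,n)$. Finally $T\ge m-1$, because the top card moves deterministically for $m-1$ steps. ∎

*Proof of Corollary 2.3.* Let $\beta_0$ be the largest cost of the three generators. By Theorem A.3, every element of $\mathrm{PSL}_2(\mathbb F_\ell)$ costs at most $C\beta_0$. This group is 2-transitive, so a uniform element of it satisfies (A) with $\beta=C\beta_0$.

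The permutation $\tau$ satisfies (B) with $s=n/4$ and $\epsilon=\frac1{12}$. Hence $\beta_0\ge c/\log^3n$. The Dirichlet form of the walk at $v$ is at least $c\beta_0^2$. ∎

In the last proof, property (T) supplies cheap permutations of small support, so that $R$ is bounded. The use of elementary matrices over rings to obtain expansion in alternating groups comes from Kassabov [16]; see also [6] and [10].

*Proof of Corollary 2.4.* Every gate is an even involution. Let $\mathcal E$ be the mean of $\Delta(g)^2$ over a random gate $g$. The Dirichlet form at $v$ is $\mathcal E/2$, so for the lower bound we must show that $\mathcal E\ge c/d$.

A *layer* is a product of gates on disjoint wires, each of the form
$$x_i\mapsto x_i+1,\qquad x_i\mapsto x_i+x_j,\qquad\text{or}\qquad x_i\mapsto x_i+x_jx_l .$$
Commuting involutions satisfy $\Delta(g_1\cdots g_r)^2\le\sum_i\Delta(g_i)^2$, as one sees by diagonalizing them together. After a uniformly random relabeling of the wires, a given layer therefore has mean squared cost at most $16d\mathcal E$. We will use only a bounded number of layers. So we may fix a labeling for which they all cost at most $\beta_0=C\sqrt{d\mathcal E}$.

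Let $r=\lfloor d/4\rfloor$, and choose four disjoint groups $x,y_1,y_2,y_3$ of $r$ wires each. Consider the ring of $r\times r$ matrices whose entries are $\mathbb F_2$-valued functions of $x$. It is generated by three elements:

- the cyclic shift matrix;
- the matrix unit $e_{11}$;
- the matrix $D=\mathrm{diag}(x_1,\dots,x_r)$.

Indeed, the first two generate all constant matrices, and $e_{1i}De_{i1}=x_ie_{11}$.

The group $EL_3$ of this ring acts on $(y_1,y_2,y_3)$ for each fixed $x$, leaving the other wires unchanged. Each generator in Theorem A.4 acts as a layer. So every element of this group costs at most $C\beta_0$.

For any Boolean function $f$, the group contains the map that adds $f(x)$ times the first bit of $y_2$ to the first bit of $y_1$. The number of strings it moves can be any multiple of $s=n2^{-r-1}$ up to $n/2$. This gives (B) with $\epsilon=\frac1{10}$ and $s\le n^{3/4}$, so that $R\le4$.

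The group also contains every invertible linear map of the $3r$ wires $y_1,y_2,y_3$. Split all $d$ wires into four nearly equal intervals. Any two intervals lie in a set of $3r$ wires. Repeating the construction six times, we find that every invertible linear map involving only two intervals costs at most $C\beta_0$.

Every element of $GL_d(\mathbb F_2)$ is a product of boundedly many such maps. To see this, write it as a product of two unitriangular matrices and a permutation matrix. Factor the triangular matrices by blocks. Write the permutation as a product of two involutions, and group their transpositions by the intervals involved.

Every nonzero translation is conjugate under $GL_d(\mathbb F_2)$ to the flip of one bit, which is a layer. So every invertible affine map costs at most $C\beta_0$. A uniform affine map is exactly uniform on pairs, which gives (A).

Theorem 3.3 now gives $\beta_0\ge c$, that is, $\mathcal E\ge c/d$. Every nontrivial irreducible representation of $A_n$ occurs in some $V_\lambda$ of dimension greater than $1$, so the lower bound follows. For the upper bound, $(-1)^{x_1}$, evaluated at the position of one card, is an eigenfunction with eigenvalue $1-1/d$. ∎

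## A Appendix

This appendix states the standard results used above.

**Theorem A.1** (branching rule; see [9]). *The representation $V_\lambda$ occurs in the space of functions on $k$-tuples of distinct points if and only if $\lambda_1\ge n-k$. Also $V_{\lambda'}\cong\mathrm{sgn}\otimes V_\lambda$.*

**Theorem A.2.** *Let $\Lambda=\max(\lambda_1,\lambda_1')$. For a uniform 3-cycle $\sigma$ and any unit vector $v\in V_\lambda$,*
$$\mathbb E\|\sigma v-v\|^2\ge2-\frac{2\Lambda^2}{(n-1)(n-2)} .$$

*Proof.* By the formula of Frobenius (see [9]), the sum of all 3-cycles acts on $V_\lambda$ as the scalar
$$\sum_{(i,j)\in\lambda}(j-i)^2-\binom n2 .$$
Let the diagonal hooks of $\lambda$ have arms $a_i$ and legs $b_i$. The numbers $a_i+\frac12$ and $b_i+\frac12$ are at most $\Lambda$ and sum to $n$. Since $\sum_{j=0}^aj^2\le(a+\frac12)^3/3$, the scalar is at most $\Lambda^2n/3$. Divide by the number $n(n-1)(n-2)/3$ of 3-cycles. ∎

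Say that a finite generating set $\Sigma$ of a group *controls it with constant $C$* if
$$\|gv-v\|\le C\max_{h\in\Sigma}\|hv-v\|$$
for every unitary representation, every vector $v$ and every group element $g$. This follows from a spectral gap, or from property (T), by projecting $v$ onto the invariant vectors.

**Theorem A.3** (Selberg; see [17, Section 4.4]). *The Cayley graphs of $\mathrm{PSL}_2(\mathbb F_\ell)$ with generators $x\mapsto x+1$ and $x\mapsto-1/x$ are expanders. Hence these generators control the group with a constant independent of the prime $\ell$.*

**Theorem A.4** (Ershov and Jaikin-Zapirain [11]). *The group $EL_3(\mathbb Z\langle t_1,t_2,t_3\rangle)$, generated by the elementary $3\times3$ matrices over the free associative ring, has property (T). Hence it is controlled, with an absolute constant, by the elementary matrices whose off-diagonal entry is $1$, $t_1$, $t_2$ or $t_3$.*
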